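\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\db}{\bar\partial}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\sL}{\mathsf L}
\newcommand{\sd}{\mathsf d}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defin}[thm]{Definition}

\title[Beyond M\'etivier's formula]{Beyond M\'etivier's formula for the $\db$-Neumann Laplacian: convex domains and pseudoconvex domains in $\C^2$}
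\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the leading term of the eigenvalue counting function of the $\db$-Neumann Laplacian on every bounded pseudoconvex domain in $\C^2$ with real-analytic boundary and, in each degree in which the spectrum is discrete, on every bounded convex subanalytic domain in $\C^n$. It has the form $c\la^\alpha(\log\la)^\beta$. The constant is an integral of densities of states of model operators against a scaling limit of measures, as in the construction of Boyarchenko and Levendorskii for Schr\"odinger operators. Without analyticity, we find the order of growth for all bounded convex domains and all pseudoconvex domains of finite type in $\C^2$. On the latter, M\'etivier's formula holds exactly when the integral in it converges.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

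\section{Introduction}

\subsection{}
Let $\Om\subset\C^n$ be a bounded pseudoconvex domain, and let
\[
\Box_q=\db\db^*+\db^*\db
\]
be the $\db$-Neumann Laplacian on $(0,q)$-forms, $1\le q\le n-1$. Inside $\Om$ it acts as $-\Delta/4$, but its boundary conditions are not elliptic, and the boundary contributes to the leading term of the counting function $N(\la,\Box_q)$. For strictly pseudoconvex domains, M\'etivier \cite{Me} proved in 1981 that $N(\la,\Box_q)\sim c\la^n$, where $c$ is the Weyl constant plus a boundary integral; see also \cite{BS}. For $n=2$, in our normalization, his formula reads
\begin{equation}\label{e:met}
N(\la,\Box_1)\sim\Big(\frac{\vol\Om}{\pi^2}+\frac1{24}\int_{\partial\Om}\frac{dS}{b}\Big)\la^2 .
\end{equation}
Here $b$ is the Levi form of a defining function $r$ with $|\nabla r|=2$, evaluated on a unit complex tangent vector.

\subsection{}
When the Levi form degenerates, the boundary integral may diverge, and much less is known. Finite type gives a subelliptic estimate \cite{Ca1}, hence a polynomial bound for $N(\la,\Box_q)$. In $\C^2$, Fu \cite{Fu} proved the converse, and also the bound $N(\la,\Box_1)=O(\la^{m+1})$ for domains of type $2m$. For convex domains, Fu and Straube \cite{FS} showed that $\Box_q$ has discrete spectrum if and only if $\partial\Om$ contains no open piece of a $q$-dimensional complex affine subspace. Zimmer \cite{Zi} found a criterion of discreteness for all domains of bounded intrinsic geometry. To our knowledge, a replacement for M\'etivier's formula has not been found for any general class of domains on which his integral diverges. The companion problem for the Kohn Laplacian is listed as open in \cite{BGSUZ}.

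We solve the $\db$-Neumann problem for two classes of domains.

\begin{thm}\label{t:intro}
Let $\Om$ be either
\begin{enumerate}[(a)]
\item a bounded pseudoconvex domain in $\C^2$ with real-analytic boundary, with $q=1$; or
\item a bounded convex subanalytic domain in $\C^n$ for which $\Box_q$ has discrete spectrum.
\end{enumerate}
Then there are $c>0$, a rational number $\alpha\ge n$ and an integer $\beta\ge0$ such that
\[
N(\la,\Box_q)\sim c\,\la^\alpha(\log\la)^\beta\qquad\text{as }\la\to+\infty .
\]
\end{thm}

Case (b) includes every bounded convex domain with real-analytic boundary, in every degree, and it also allows edges and corners. The exponents are those of the explicit integral \eqref{e:V}, and the constant is given by \eqref{e:main}.

\subsection{}
The main idea comes from the work of Boyarchenko and Levendorskii \cite{BL} on Schr\"odinger operators with polynomial fields. They dilate the canonical measure of a coadjoint orbit, divide by $\la^\alpha(\log\la)^\beta$, and take a weak limit. The limit lives on a family of simpler operators, and their conjectural formula integrates the counting functions of these operators. The construction requires no description of the set where the fields degenerate, because the limit measure selects the relevant models.

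We apply this construction to the volume of the metric $h+\la I$, where $h$ is comparable to the Bergman metric and $I$ is the Euclidean metric. A point $z\in\Om$ is sent to the domain $\Om$, viewed in coordinates in which the unit ball of $h+\la I$ at $z$ has unit size. This gives measures $\nu_\la$ on a compact space of models. A theorem on integrals of subanalytic functions, which takes the place of Nilsson's theorem in \cite{BL}, shows that they have a normalized weak limit. None of the conjectures of \cite{BL} is assumed.

\subsection{}
Laws of the same shape were obtained for analytic sub-Riemannian Laplacians in \cite{CHT}, also with the help of subanalytic geometry. That work rests on nilpotent approximation of a sum of squares. The $\db$-Neumann problem need not satisfy maximal estimates, even on convex domains in $\C^3$ \cite{Der}, and its models are of a different kind. In the limit the Euclidean metric collapses along the fibers of a polynomial map, and the model operator acts on forms that are holomorphic along these fibers. Our main analytic result, Proposition \ref{p:cont}, is that the $\db$-Neumann problem remains continuous through this collapse.

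Rescaling of domains goes back to Pinchuk \cite{Pi} and, for convex domains, to Frankel \cite{Fr}. Our geometric hypothesis is a more rigid form of Zimmer's \cite{Zi}. The two-sided bound in Theorem \ref{t:order} is an analogue of the Fefferman--Phong estimate \cite{FP}.

\subsection{}
Section \ref{s:main} describes the construction and states the results, which are proved in Section \ref{s:proof}. In Section \ref{s:classical} we find the exact range of validity of \eqref{e:met} among domains of finite type. In Section \ref{s:ex} we replace Fu's bound by the optimal one and treat complex ellipsoids. The continuity of the model operators is proved in Appendix A, and auxiliary estimates in Appendix B. We do not treat the Kohn Laplacian, or general real-analytic pseudoconvex domains in dimension $n\ge3$.

\subsection{Notation and terminology}
We write $\B$ for the unit ball of $\C^n$ and $\cL_\varphi$ for the Levi form of a function $\varphi$. Constants $c,C$, and those implicit in $\asymp$, are positive and independent of $z$ and $\la$. ``Subanalytic'' means globally subanalytic. This class is closed under first-order definitions.

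Let $\Lambda=\bigoplus\Lambda^q$ be the exterior algebra on orthonormal generators $e_j=d\bar z_j$. Let $\iota_j$ be the adjoint of $e_j\wedge$, and $\mathsf p_q$ the projection onto $\Lambda^q$. The operator $\db=\sum e_j\wedge\partial/\partial\bar z_j$ has its maximal domain in $L^2(\Om)\otimes\Lambda$. Then $\cD=\db+\db^*$ is self-adjoint, $\|\cD u\|^2=\|\db u\|^2+\|\db^*u\|^2$, and $\Box=\cD^2$. For $1\le q\le n$, let $H_q$ be the restriction of $\Box_{q-1}$ to $(\ker\db)^\perp$. By H\"ormander's theorem $H_q$ is invertible, and
\begin{equation}\label{e:split}
\Box_q\cong H_q\oplus H_{q+1}\quad(1\le q<n),\qquad \Box_n\cong H_n .
\end{equation}
Finally, $N(\la,A)$ is the rank of the spectral projection of $A$ for $[0,\la]$.

\section{Main results}\label{s:main}

\subsection{Scaling atlases}

\begin{defin}
A \emph{scaling atlas} for $\Om$ is a Borel family $(\Phi_z)_{z\in\Om}$ of polynomial automorphisms of $\C^n$, with $\deg\Phi_z^{\pm1}$ bounded, $\Phi_z(0)=z$ and $\Phi_z(\B)\subset\Om$, such that the metric $h_z(v)=|\Phi_z'(0)^{-1}v|^2$ has the following properties.
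\begin{enumerate}[(S1)]
\item On $\B$, each of $\Phi_z^*h$ and $\Phi_z^*I$ is comparable to its value at $0$, uniformly in $z$.
\item There is a real $\varphi\in C^\infty(\Om)$ with $\cL_\varphi\asymp h$ and $|\partial\varphi(v)|^2\le Ch(v)$.
\end{enumerate}
The atlas is \emph{subanalytic} if $\Om$ and the coefficients of $\Phi_z$, as functions of $z$, are subanalytic.
\end{defin}

Multiplying $\varphi$ by a small constant, we always assume $|\partial\varphi(v)|^2\le\frac12\cL_\varphi(v)$.

\begin{prop}\label{p:atlas}
Every bounded convex domain has a scaling atlas, in which the unit ball of $h_z$ is comparable to
\[
\mathcal I_z=\{v: z+tv\in\Om\text{ for all }t\in\C,\ |t|\le1\}.
\]
Every smooth bounded pseudoconvex domain of finite type in $\C^2$ has a scaling atlas, with $h$ comparable to the Bergman metric. For the domains of Theorem \ref{t:intro} these atlases can be chosen subanalytic.
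\end{prop}

The proof is in Appendix B. From now on we fix a scaling atlas and $1\le q\le n$. Let $\mu_1(z)\le\dots\le\mu_n(z)$ be the eigenvalues of $h_z$, and put
\begin{equation}\label{e:V}
J_\la(z)=\prod_{j=1}^n(\mu_j(z)+\la),\qquad V_q(\la)=\int_{\{\mu_q\le\la\}}J_\la\,dV .
\end{equation}

\begin{thm}\label{t:order}
For all $\la>0$, with infinite values allowed,
\[
C^{-1}V_q(\la/C)\le N(\la,H_q)\le CV_q(C\la).
\]
The same bounds hold for $N(\la,\Box_q)$.
\end{thm}

The last statement follows from the first, by \eqref{e:split} and $V_{q+1}\le V_q$.

\subsection{The space of models}
For $z\in\Om$ and $\la\ge0$, put
\[
\Psi_{z,\la}=\Phi_z\circ\big(I+\la\Phi_z'(0)^*\Phi_z'(0)\big)^{-1/2},\qquad
D_{z,\la}=\Psi_{z,\la}^{-1}(\Om),\qquad F_{z,\la}=\sqrt\la\,(\Psi_{z,\la}-z).
\]
The metric $\Psi_{z,\la}^*(h+\la I)$ equals $I$ at the origin, and by (S1) it is comparable to $I$ on $\B$. In particular, the coefficients of $F_{z,\la}$ are bounded. The real Jacobian of $\Psi_{z,\la}$ is the constant $1/J_\la(z)$. For $\la>0$, the map
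\begin{equation}\label{e:U}
u\mapsto J_\la(z)^{-1/2}\,u\circ\Psi_{z,\la},
\end{equation}
applied to each coefficient, is therefore unitary onto $L^2(D_{z,\la})\otimes\Lambda$. It takes $\la^{-1/2}\db$ to $\db_F=\sum e_j\wedge\partial/\partial\bar F_j$, where $F=F_{z,\la}$ is regarded as a coordinate system.

Let $\sd_{z,\la}(\zeta)=\min(1,\dist(\zeta,\C^n\setminus D_{z,\la}))$ and $\Theta_{z,\la}=(\sd_{z,\la},F_{z,\la})$. Define $\cM$ to be the closure of $\{\Theta_{z,\la}:z\in\Om,\ \la>0\}$ under locally uniform convergence on $\C^n$. This space is compact and metrizable. For $\Theta=(\sd,F)\in\cM$, let $D_\Theta$ be the component of $\{\sd>0\}$ containing $\B$.

Let $s_q(\Theta)$ be the $q$-th largest eigenvalue of $F'(0)^*F'(0)$, and put $\cM_q=\{s_q>0\}$. Note that
\begin{equation}\label{e:sq}
s_q(\Theta_{z,\la})=\la/(\la+\mu_q(z)).
\end{equation}

\subsection{Model operators}
At a general point of $\cM$, the map $F$ is not invertible, and we define $\db_F$ as a linear relation $T_\Theta$ in $L^2(D_\Theta)\otimes\Lambda$. A pair $(u,a)$ belongs to $T_\Theta$ if there are $v_1,\dots,v_n\in L^2(D_\Theta)\otimes\Lambda$ with
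\begin{equation}\label{e:T}
\frac{\partial u}{\partial\bar\zeta_l}=\sum_j\overline{\partial_lF_j}\;v_j\quad(1\le l\le n),\qquad a=\sum_je_j\wedge v_j .
\end{equation}
The adjoint relation $T_\Theta^*$ consists of the pairs $(u',b')$ such that $\ip a{u'}=\ip u{b'}$ for all $(u,a)\in T_\Theta$. Put
\[
\cD_\Theta=\{(u,a+b):(u,a)\in T_\Theta,\ (u,b)\in T_\Theta^*\}.
\]
Recall that a self-adjoint relation defines a self-adjoint operator in the closure of its domain. Functions of an operator that acts in a subspace will be extended by zero to the orthogonal complement.

\begin{prop}\label{p:cont}
\begin{enumerate}[(a)]
\item The relation $\cD_\Theta$ is self-adjoint. There is a positive injective self-adjoint operator $H_{q,\Theta}$ in a closed subspace of $L^2(D_\Theta)\otimes\Lambda^{q-1}$ such that
\begin{equation}\label{e:H}
f(H_{q,\Theta})=\mathsf p_{q-1}\,g(\cD_\Theta)\,\mathsf p_q\,g(\cD_\Theta)\,\mathsf p_{q-1},\qquad g(x)=\operatorname{sgn}(x)f(x^2)^{1/2},
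\end{equation}
for $0\le f\in C_c(0,\infty)$. For $\Theta=\Theta_{z,\la}$ it is the image of $H_q/\la$ under \eqref{e:U}.
\item For $f\in C_c(0,\infty)$ and $u\in L^2(\B)\otimes\Lambda^{q-1}$, the function $\ip{f(H_{q,\Theta})u}u$ is continuous on $\cM$.
\item $H_{1,\Theta}$ is the operator of the closed form $u\mapsto\min\{\|a\|^2:(u,a)\in T_\Theta\}$ on functions, with its kernel removed.
\end{enumerate}
\end{prop}

The proof is in Appendix A. For small $\eps>0$, put $\kappa_\eps=1_{\eps\B}/\vol(\eps\B)$ and
\[
\rho_q^\eps(f,\Theta)=\sum_{|K|=q-1}\ip{f(H_{q,\Theta})\kappa_\eps e_K}{\kappa_\eps e_K}.
\]
If $f(H_{q,\Theta})$ has a continuous kernel, this tends to the trace of that kernel at $(0,0)$ as $\eps\to0$.

\subsection{The limit measure}
Let $\nu_\la$ be the image of $J_\la\,dV$ under $z\mapsto\Theta_{z,\la}$. Write $\ell(\la)=\la^\alpha(\log\la)^\beta$, and consider the condition
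\begin{equation}\label{e:hyp}
V_q(\la)\asymp\ell(\la)\quad\text{and}\quad \nu_\la/\ell(\la)\to\nu\ \text{ in }C_c(\cM_q)^*\qquad(\la\to+\infty).
\end{equation}
The convergence is weak-$*$. Any fixed ball in $\Om$ contributes $c\la^n$ to $V_q$, so that $\alpha\ge n$.

\begin{prop}\label{p:limit}
If the atlas is subanalytic and $V_q$ is finite, then \eqref{e:hyp} holds for some rational $\alpha$, some integer $\beta\ge0$ and some Radon measure $\nu$ on $\cM_q$.
\end{prop}

\begin{proof}
We use the following theorem \cite{CLR,CM}. If $a(z,\la)$ is subanalytic and integrable in $z$ for each $\la$, then $\int a\,dV$ is a polynomial in subanalytic functions of $\la$ and their logarithms. Subanalytic functions of one variable have convergent Puiseux expansions at infinity. Hence such an integral either vanishes for large $\la$ or is asymptotic to a nonzero multiple of $\la^{\alpha'}(\log\la)^{\beta'}$, with $\alpha'$ rational and $\beta'\ge0$ an integer. Applied to $V_q$, this defines $\ell$.

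Fix $0<\eta<1$. By \eqref{e:sq}, $\nu_\la\{s_q\ge\eta\}\le V_q(\la/\eta)=O(\ell(\la))$. Let $P$ be a real polynomial in finitely many values of $\sd$ and in the real and imaginary parts of the coefficients of $F$. The theorem applies to $\int(s_q-\eta)_+P\,d\nu_\la$. This integral is $O(\ell(\la))$, so its quotient by $\ell(\la)$ converges. By the Stone--Weierstrass theorem, the functions $(s_q-\eta)_+P$ are dense in $C_0(\{s_q>\eta\})$. The Riesz representation theorem now gives $\nu$.
\end{proof}

\subsection{The asymptotic formula}

\begin{thm}\label{t:main}
Assume \eqref{e:hyp}. Then the density of states $\rho_q=\lim_{\eps\to0}\rho^\eps_q(1_{(0,1]},\cdot)$ exists in $L^1(\nu)$, its integral is positive, and
\begin{equation}\label{e:main}
N(\la,H_q)\sim\la^\alpha(\log\la)^\beta\int_{\cM_q}\rho_q(\Theta)\,d\nu(\Theta).
\end{equation}
\end{thm}

Theorem \ref{t:intro} follows. In case (a) the domain is of finite type \cite{DiF}, so in both cases the spectrum is discrete. By Theorem \ref{t:order}, $V_q$ and $V_{q+1}$ are finite. By Propositions \ref{p:atlas} and \ref{p:limit}, formula \eqref{e:main} applies to both summands in \eqref{e:split}.

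\section{Proof of the asymptotic formula}\label{s:proof}

\subsection{Three estimates}
Define an endomorphism $\sL$ of $\Lambda$ by $\ip{\sL u}u=\sum\varphi_{j\bar l}\ip{\iota_ju}{\iota_lu}$. Its eigenvalues on $\Lambda^q$ are the sums of $q$ eigenvalues of $\cL_\varphi$. For real $\chi$, we have $\ip{\db\chi\wedge v}w=\ip v{\sum_j\partial_j\chi\,\iota_jw}$. Therefore, pointwise,
\begin{equation}\label{e:pt}
\sL\ge c\mu_q\ \text{ on }\Lambda^q,\qquad |\sL^{-1/2}(\db\chi\wedge v)|\le|\partial\chi|_{\cL_\varphi}|v| .
\end{equation}
The next lemma collects known inequalities. Appendix B derives them in the form we need, which assumes no regularity of the boundary.

\begin{lem}\label{l:est}
For $u\in\Dom\cD$ and $t\in\R$,
\begin{gather}
\sum_j\|\partial u/\partial\bar z_j\|^2\le\|\cD u\|^2,\label{e:E1}\\
\int_{\{|\varphi-t|\le1\}}\ip{\sL u}u\,dV\le C\|\cD u\|^2.\label{e:E2}
\end{gather}
For $u\in L^2$ with $\db u\in L^2_{\rm loc}$,
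\begin{equation}\label{e:E3}
\dist(u,\ker\db)\le\sqrt2\,\|\sL^{-1/2}\db u\|.
\end{equation}
\end{lem}

\subsection{Geometry of the charts}
Let $g_\la=\cL_\varphi+\la I$. This is a smooth metric comparable to $h+\la I$. We denote its distance by $d_\la$ and its balls by $B_\la(z,R)$. In the next lemma we omit the subscripts $z,\la$.

\begin{lem}\label{l:geom}
\begin{enumerate}[(a)]
\item $B_\la(z,cr)\subset\Psi(r\B)\subset B_\la(z,Cr)$ for $r\le1$, and
\[
|\log\mu_j(z)-\log\mu_j(z')|\le C(1+d_0(z,z')).
\]
\item On $\Psi^{-1}B_\la(z,R)$ we have $|\zeta|\le C_R$, $\sd\ge C_R^{-1}$ and $C_R^{-1}I\le\Psi^*g_\la\le C_RI$.
\item $\Psi^*h\le C\sd^{-2}I$ on $D$.
\item For $\la>0$ there is a holomorphic $f_0$ on $D$ with $f_0(0)=1$ and $\int_D|f_0|^2e^{-C|F|^2}\le C$.
\end{enumerate}
\end{lem}

\begin{proof}
The inclusions in (a) hold because $\Psi$ is a homeomorphism of $\C^n$ and $\Psi^*g_\la\asymp I$ on $\B$. By (S1) and the min-max principle, $\mu_j\asymp\mu_j(z)$ on $\Phi_z(\B)$, which gives the rest of (a).

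If $d_\la(z,z')\le c$, then by (a) the map $\Psi_{z,\la}^{-1}\Psi_{z',\la}$ sends a fixed ball into $\B$. Its degree is bounded, hence so are its coefficients. If $d_\la(z,z')\le R$, this map and its inverse are compositions of $O(1+R)$ such maps. This proves (b).

For (c) and (d), fix $0\le\eta\le1$ in $C_c^\infty(\B)$, equal to $1$ on $\frac12\B$. The function $w=\exp(-e^{\varphi(z)-\varphi})$ is plurisubharmonic, $0<w<1$, and $\cL_w\ge c\cL_\varphi$ on $\Phi_z(\B)$. For a large constant $C_1$, the function
\[
\psi=\eta\log|\zeta|+C_1(w\circ\Psi+|F|^2)
\]
is therefore plurisubharmonic on $D$, with $\cL_\psi\ge I$ on $\B$.

Take $\la=0$, so that $\psi\le C_1$. Let $\gamma$ be a holomorphic map from the unit disc to $D$ with $\gamma(0)=0$. The maximum principle gives $\psi(\gamma(t))\le C_1+\log|t|$, whence $|\gamma'(0)|\le e^{C_1}$. Thus the derivative at the center of any holomorphic disc in $\Om$ has bounded $h$-length. Applying this to the images of affine discs in $D_{z,\la}$ proves (c).

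For (d), solve $\db v=\db\eta$ on $D$ by H\"ormander's theorem with the weight $2n\psi$. Then $\int|v|^2e^{-2n\psi}\le C$. This forces $v(0)=0$, and we take $f_0=\eta-v$.
\end{proof}

The volume form of $g_\la$ is comparable to $J_\la dV$. By (a) and (b), balls of radius $r\le R$ have volume between $C_R^{-1}r^{2n}$ and $C_Rr^{2n}$. Hence for $r\le1$ we can cover $\Om$ by balls of radius $r$ whose dilates by any fixed factor have bounded overlap.

\subsection{Localization}
Put $\|u\|_\la^2=\|u\|^2+\la^{-1}\|\cD u\|^2$. Let $(A_\eps u)(z)$ be the mean of $u$ over $\Psi_{z,\la}(\eps\B)$.

\begin{lem}\label{l:loc}
Let $u\in\Dom\db$ have degree $q-1$ and be orthogonal to $\ker\db$. For small $\eps$ and large $M$,
\[
\|u-A_\eps u\|\le C\eps\|u\|_\la,\qquad \|1_{\{\mu_q>M\la\}}u\|\le\frac C{\log M}\|u\|_\la .
\]
\end{lem}

\begin{proof}
Note that $\db^*u=0$. On $\B$ we have $|\Psi'|\le C\la^{-1/2}$. Apply the interior estimate
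\[
\|\nabla v\|_{L^2(\frac12\B)}\le C\Big(\|v\|_{L^2(\B)}+\sum_l\|\partial v/\partial\bar\zeta_l\|_{L^2(\B)}\Big)
\]
to $v=u\circ\Psi$, sum over a cover with bounded overlap, and use \eqref{e:E1}. This gives $\int|\nabla u|_{g_\la}^2dV\le C\|u\|_\la^2$, where the gradient is taken coefficientwise.

Now cover $\Om$ by cells $\Psi_{y,\la}(\eps\B)$ such that the larger cells $U_y=\Psi_{y,\la}(C\eps\B)$ have bounded overlap. If $z$ lies in the small cell, then $\Psi_{z,\la}(\eps\B)$ is contained in $U_y$ and has comparable volume. So the integral of $|u-A_\eps u|^2$ over the small cell is at most $C\int_{U_y}|u-u_y|^2$, where $u_y$ is the mean over $U_y$. The Poincar\'e inequality in the chart bounds this by $C\eps^2\int_{U_y}|\nabla u|^2_{g_\la}$. Summing gives the first estimate.

By Lemma \ref{l:geom}(a), the sets $\{\mu_q\le\sqrt M\la\}$ and $\{\mu_q>M\la\}$ are at $d_0$-distance at least $c\log M$. Choose a locally Lipschitz function $0\le\chi\le1$ that equals $0$ on the first set and $1$ on the second, with $|\partial\chi|_{\cL_\varphi}\le C/\log M$. Let $P$ be the projection onto $\ker\db$. By \eqref{e:E3} and \eqref{e:pt},
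\[
\|(1-P)\chi u\|\le CM^{-1/4}\la^{-1/2}\|\db u\|+C\|u\|/\log M .
\]
For $v\in\ker\db$, the same inequalities give
\[
|\ip{\chi u}v|=|\ip u{(1-P)\chi v}|\le C\|u\|\|v\|/\log M .
\]
This bounds $P\chi u$ and proves the second estimate.
\end{proof}

\subsection{Proof of Theorem \ref{t:order}}
Let $u_1,\dots,u_N$ be orthonormal in the spectral subspace of $H_q$ for $[0,\la]$. By Lemma \ref{l:loc}, we can fix $\eps$ and $M$ so that $\int_{\{\mu_q\le M\la\}}|A_\eps u_j|^2\ge\frac12$ for each $j$. Bessel's inequality gives $\sum_j|A_\eps u_j(z)|^2\le C\eps^{-2n}J_\la(z)$. Hence $N\le CV_q(M\la)$.

For the lower bound, let $\mu_q(z)\le\la$, and work on $D=D_{z,\la}$ by means of \eqref{e:U}. By \eqref{e:sq}, some $q\times q$ minor $m=\det(\partial_lF_j)_{j\in K,\,l\in K'}$ satisfies $|m(0)|\ge c$. For $u=\sum u_Le_L$, let $u^\flat=\sum u_L\,d\bar F_L$. This is a differential form on $D$, and $\db u^\flat=(\db_Fu)^\flat$. With $\eta$ and $f_0$ as in Lemma \ref{l:geom}, define a functional on forms of degree $q-1$ by
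\[
\mathcal R(u)=\int\eta\,\bar f_0\,m\,(\db u^\flat)_{K'}\,dV .
\]
Integration by parts gives $|\mathcal R(u)|\le C\|u\|_{L^2(\B)}$, and $\mathcal R$ vanishes on $\ker\db_F$.

Fix $\chi\in C_c^\infty(\C^n)$ equal to $1$ on a ball that contains all the sets $F_{z,\la}(\B)$. Put $i=\min K$ and
\[
u_0=f_0\,\chi(F)\,\bar F_i\,e_{K\setminus\{i\}} .
\]
Then $\|u_0\|+\|\db_Fu_0\|\le C$, and $\db_Fu_0=f_0e_K$ on $\B$. By the sub-mean value inequality, $\mathcal R(u_0)=\int\eta|f_0m|^2\ge c$.

Let $E$ be the spectral projection of $H_q/\la$ for $[0,M]$. The form $u_0-Eu_0$ is within $CM^{-1/2}$ of $\ker\db_F$. For a large fixed $M$ we get $|\mathcal R(Eu_0)|\ge c/2$. Back on $\Om$, this implies
\[
\Tr\big(E\,1_{\Psi_{z,\la}(\B)}E\big)\ge\|1_{\Psi_{z,\la}(\B)}E\|^2\ge c .
\]
Integrate over $\{\mu_q\le\la\}$ against $J_\la dV$. The points $z$ whose cell contains a given $x$ lie in $B_\la(x,C)$, which has bounded volume. Hence $\Tr E\ge cV_q(\la)$. \qed

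\subsection{Proof of Theorem \ref{t:main}}
The spectrum of $H_q$ is discrete by Theorem \ref{t:order}. Let $(u_j)$ be an orthonormal eigenbasis, with eigenvalues $\la_j$. Let $0\le f\in C_c(0,T)$, where $T>1$. By Proposition \ref{p:cont}(a),
\[
\sum_jf(\la_j/\la)\,|A_\eps u_j(z)|^2=\rho_q^\eps(f,\Theta_{z,\la})\,J_\la(z).
\]
Choose $0\le w_M\le1$ in $C_c(\cM_q)$, increasing with $M$ and equal to $1$ on $\{s_q\ge1/(1+M)\}$. We also regard $w_M$ as a function of $z$. Lemma \ref{l:loc} gives
\begin{equation}\label{e:tr}
\begin{split}
\int w_M^2\,\rho_q^\eps(f,\cdot)\,d\nu_\la&=\sum_jf(\la_j/\la)\|w_MA_\eps u_j\|^2\\
&=\Big(1+O_T\big(\eps+(\log M)^{-1}\big)\Big)\Tr f(H_q/\la).
\end{split}
\end{equation}
The integrand on the left belongs to $C_c(\cM_q)$, by Proposition \ref{p:cont}(b). So the left side, divided by $\ell(\la)$, converges. Since $\eps$ and $M$ are arbitrary, the limit
\[
\sigma(f)=\lim_{\la\to\infty}\Tr f(H_q/\la)/\ell(\la)
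\]
exists. Letting $M\to\infty$, we also get
\begin{equation}\label{e:sig}
\int\rho_q^\eps(f,\cdot)\,d\nu=(1+O_T(\eps))\,\sigma(f).
\end{equation}
This is a pair of inequalities between Radon measures on $(0,T)$, so it extends to bounded Borel $f\ge0$ supported there.

Since $\ell(a\la)/\ell(\la)\to a^\alpha$, the measure $\sigma$ is homogeneous of degree $\alpha$. Thus $\sigma=c_0\,d(x^\alpha)$. No mass is lost at $0$, because $\limsup N(a\la,H_q)/\ell(\la)\le Ca^\alpha$ by Theorem \ref{t:order}. Hence $N(\la,H_q)/\ell(\la)\to c_0$, and $c_0>0$ by the lower bound in the same theorem.

Finally, repeat \eqref{e:tr} with $\kappa_\eps-\kappa_{\eps'}$ in place of $\kappa_\eps$, and pass to $f=1_{(0,1]}$ as before. The result is
\[
\int\sum_K\|f(H_{q,\Theta})(\kappa_\eps-\kappa_{\eps'})e_K\|^2\,d\nu(\Theta)\le C(\eps+\eps')^2 .
\]
So the functions $\rho_q^\eps(f,\cdot)^{1/2}$ converge in $L^2(\nu)$ as $\eps\to0$. Thus $\rho_q$ exists, and $\int\rho_q\,d\nu=c_0$ by \eqref{e:sig}. \qed

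\section{The classical formula}\label{s:classical}

\subsection{Models fibered by half-planes}
Let $n=2$ and $q=1$. The boundary models that occur below are
\[
D_p=\{2\Re\zeta_2+p(\zeta_1)<0\},\qquad F(\zeta)=(\zeta_1,0),\qquad p=a|\zeta_1|^{2m},\quad a>0,
\]
up to a polynomial automorphism of the source and a complex affine isometry of the target. These changes only multiply the diagonal of a kernel by a constant Jacobian.

By Proposition \ref{p:cont}(c), the model operator comes from the form $\|\partial u/\partial\bar\zeta_1\|^2$ on functions holomorphic in $\zeta_2$. By the Paley--Wiener theorem such a function is $\int_0^\infty e^{s\zeta_2}u_s(\zeta_1)\,ds$, and
\[
\|u\|^2=\pi\int_0^\infty\frac{ds}s\int_\C|u_s|^2e^{-sp}\,dA .
\]
So the operator is the direct integral of the operators $\db^*\db$ in $L^2(\C,e^{-sp})$. These are unitarily equivalent to Schr\"odinger operators with polynomial magnetic and electric fields.

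Let $E_s$ be the kernel of the spectral projection for $(0,1]$ in $L^2(\C,e^{-sp})$. By homogeneity it vanishes for large $s$. By elliptic regularity it is smooth, locally uniformly for bounded $s$. The model projection therefore has a continuous kernel, with diagonal
\begin{equation}\label{e:diag}
E(\zeta,\zeta)=\frac1\pi\int_0^\infty s\,e^{2s\Re\zeta_2}E_s(\zeta_1,\zeta_1)\,ds .
\end{equation}

\subsection{M\'etivier's formula}

\begin{thm}\label{t:met}
Let $\Om\subset\C^2$ be a smooth bounded pseudoconvex domain of finite type. If $1/b\in L^1(\partial\Om)$, then \eqref{e:met} holds. Otherwise $N(\la,\Box_1)/\la^2\to\infty$.
\end{thm}

\begin{proof}
Let $2m$ be the maximal type. For $z$ near the boundary, let $x$ be the nearest boundary point and $\delta=|z-x|$. By \S\ref{ss:catlin},
\[
\mu_1\ge c\big(b(x)/\delta+\delta^{-1/m}\big),\qquad\mu_2\asymp\delta^{-2}.
\]
If $b(x)>0$, then also $\mu_1\asymp b(x)/\delta$ for all small $\delta$. On $\{\mu_1\le M\la\}$ we thus have
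\begin{equation}\label{e:region}
\delta\ge c_M\big(b(x)/\la+\la^{-m}\big),\qquad J_\la\le C_M\la(\la+\delta^{-2}).
\end{equation}
Integration in $\delta$, and Fatou's lemma for the lower bound, give
\begin{equation}\label{e:V1}
V_1(\la)\le C\la^2\Big(1+\int_{\partial\Om}\frac{dS}{b+\la^{1-m}}\Big),\qquad
\liminf\frac{V_1(\la)}{\la^2}\ge c\int_{\{b>0\}}\frac{dS}b .
\end{equation}
The function $b$ vanishes to order at most $2m-2$, so $\{b=0\}$ has measure zero. The second assertion now follows from Theorem \ref{t:order}.

Suppose that $1/b$ is integrable. By \eqref{e:region}, the $J_\la dV$-measure of the part of $\{\mu_1\le M\la\}$ outside the two regions
\[
\{\delta\ge\eta\},\qquad\{b(x)\ge\eta,\ \delta\le1/(\eta\la)\}
\]
is at most $C_M\la^2\big(\eta+\int_{\{b<\eta\}}dS/b\big)$.

In the first region $J_\la\sim\la^2$, and $\Theta_{z,\la}$ tends to a model with $D=\C^2$ and $F$ unitary. Its density of states is that of $-\Delta/4$ on $\R^4$, namely $1/(2\pi^2)$.

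In the second region put $\delta=t/\la$. By \eqref{e:nf}, $\Theta_{z,\la}$ tends to the model $D_p$ with $p=b(x)|\zeta_1|^2$, based at $(0,-t)$. The tangential coordinate is stretched by $\sqrt\la$ and the normal one by $\la$, so the Jacobian is $\la^3$.

Dominated convergence gives \eqref{e:hyp} with $\ell=\la^2$. By Theorem \ref{t:main} and \eqref{e:diag},
\[
\frac{N(\la,H_1)}{\la^2}\to\frac{\vol\Om}{2\pi^2}+\int_{\partial\Om}dS\ \frac1{2\pi}\int_0^\infty E_s(0,0)\,ds .
\]
For the weight $e^{-sb|\zeta_1|^2}$, the positive eigenvalues are the Landau levels $jsb$, $j\ge1$, each of density $sb/\pi$. The boundary integrand is therefore $\sum_j(4\pi^2bj^2)^{-1}=1/(24b)$. Finally, $H_2\cong\Box_2$ is the Dirichlet realization of $-\Delta/4$, which adds another $\vol\Om/(2\pi^2)$.
\end{proof}

\section{Examples of domains with degenerate Levi form}\label{s:ex}

\subsection{The strongest degeneration in $\C^2$}

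\begin{prop}
If $\Om\subset\C^2$ is smooth, bounded and pseudoconvex of type $2m\ge4$, then $N(\la,\Box_1)=O(\la^{m+1/2})$. This order is attained.
\end{prop}

\begin{proof}
Since $b$ vanishes to order at most $2m-2$, the set $\{b\le s\}$ has area $O(s^{1/(2m-2)})$. The first integral in \eqref{e:V1} is therefore $O(\la^{m-3/2})$.

For sharpness, take $\Om=\{(\log|z_1|)^{2m}+(\log|z_2|)^2<1\}$. If $|\log|z_1||\le\delta^{1/2m}$, then $\Om$ contains the disc about $z$ of radius $c\delta^{1/2m}$ in the $z_1$-direction. By the proof of Lemma \ref{l:geom}(c), $\mu_1\le C\delta^{-1/m}$ at such points. Those with $C'\la^{-m}\le\delta\le2C'\la^{-m}$ fill a set of volume $\asymp\la^{-m-1/2}$. On this set $\mu_1\le\la$ and $J_\la\ge c\la^{1+2m}$.
\end{proof}

\subsection{Complex ellipsoids}

\begin{prop}
Let $\Om=\{\sum_j|z_j|^{2m_j}<1\}$ with integers $m_1\ge\dots\ge m_n\ge1$, and let $1\le q<n$. Put $\varkappa=n-q-\sum_{j\le q}(m_j-1)^{-1}$, with $\varkappa=-\infty$ if $m_q=1$. Then, for some $c>0$,
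\[
N(\la,\Box_q)\sim
\begin{cases}
c\,\la^n&\text{if }\varkappa<0,\\
c\,\la^n\log\la&\text{if }\varkappa=0,\\
c\,\la^{n+(m_q-1)\varkappa}&\text{if }\varkappa>0.
\end{cases}
\]
\end{prop}

These correspond to the weak, intermediate and strong degeneration cases of \cite{BL}.

\begin{proof}
By Theorems \ref{t:intro} and \ref{t:order}, it suffices to find the order of $V_q$. Put $\delta=1-\sum|z_j|^{2m_j}$ and $\tau_j^{-2}=|z_j|^{2m_j-2}/\delta+\delta^{-1/m_j}$. The remainder in the first-order Taylor expansion of $|z_j+v_j|^{2m_j}$ is comparable to $|z_j|^{2m_j-2}|v_j|^2+|v_j|^{2m_j}$. By Proposition \ref{p:atlas},
\[
h(v)\asymp\delta^{-2}|\partial\delta(v)|^2+\sum_j\tau_j^{-2}|v_j|^2 .
\]
Near a boundary point with $z_i\ne0$, the term $j=i$ is dominated by the others. So the eigenvalues of $h$ there are comparable to $\delta^{-2}$ and $\tau_j^{-2}$, $j\ne i$.

The region $\delta\ge c/\la$ contributes $\asymp\la^n$ to $V_q$. Let $\delta=t/\la$ with $t\le c$. Then $\mu_q\le\la$ requires $q$ of the numbers $\tau_j^{-2}$ to be $O(\la)$. Up to constants, $\tau_j^{-2}\le\la$ means that $m_j>1$, $t\ge\la^{1-m_j}$ and $|z_j|^2\le t^{1/(m_j-1)}$. The integral of $\tau_j^{-2}+\la$ in $z_j$ is $\asymp\la t^{1/(m_j-1)}$ under this restriction, and $\asymp\la/t$ without it. The largest contribution comes from restricting $z_1,\dots,z_q$. When $m_q>1$, it is
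\begin{equation}\label{e:ell}
\asymp\la^n\int_{\la^{1-m_q}}^1t^{-\varkappa}\,\frac{dt}t .
\end{equation}
This gives the three cases.
\end{proof}

\subsection{The constant in a strongly degenerate case}
Let $\Om=\{|z_1|^{2m}+|z_2|^2<1\}$ with $m\ge3$. Then $\ell=\la^m$, and \eqref{e:ell} is dominated by its lower limit. So $\nu$ comes from the points
\[
z_1=\la^{-1/2}\zeta_1,\qquad z_2=e^{i\theta}(1+\la^{-m}\zeta_2),
\]
with $\zeta$ bounded and $\zeta_2$ real. At these points the model is $D_p$ with $p=|\zeta_1|^{2m}$.

Let $\omega_j$ be the positive eigenvalues of $\db^*\db$ in $L^2(\C,e^{-p})$. For the weight $e^{-sp}$ they become $s^{1/m}\omega_j$. Integrating \eqref{e:diag} over $\zeta_1$, $\zeta_2$ and $\theta$, we obtain
\[
N(\la,\Box_1)\sim\la^m\int_0^\infty\#\{j:s^{1/m}\omega_j\le1\}\,ds=\la^m\sum_j\omega_j^{-m}.
\]

\appendix

\section{Continuity of the model operators}

We prove Proposition \ref{p:cont}. Let $\Theta_{z_k,\la_k}\to\Theta=(\sd,F)$, and put $D=D_\Theta$. Write $\Psi_k$, $D_k$, $F_k$ for the objects attached to $(z_k,\la_k)$. Put $\db_k=\db_{F_k}$, $\cD_k=\db_k+\db_k^*$ and $g_k=\Psi_k^*g_{\la_k}$. Square integrable forms are extended by zero to $\C^n$. Every compact subset of $D$ lies in $D_k$ for large $k$.

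\subsection{Weak limits}

\begin{lem}\label{l:weak}
Let $u_k'$ be bounded in the graph norm of $\cD_k$. Suppose that $u_k'$, $\db_ku_k'$ and $\db_k^*u_k'$ converge weakly on $D$ to $u'$, $a'$ and $b'$. Then $(u',a')\in T_\Theta$ and $(u',b')\in T^*_\Theta$.
\end{lem}

\begin{proof}
We pass to subsequences freely. By \eqref{e:E1}, the forms $\partial u_k'/\partial\bar F_{k,j}$ are bounded in $L^2(D_k)$. By the chain rule, their weak limits satisfy \eqref{e:T}. This proves the first claim.

For the second claim we need cutoff functions. Let $r_k$ be the $g_k$-distance from $0$, and put $\varphi_k=\varphi\circ\Psi_k-\varphi(z_k)$. The set $\{r_k<R\}$ is connected. By Lemma \ref{l:geom}(b), for large $k$ it lies in a fixed compact subset of $D$. Conversely, Lemma \ref{l:geom}(c) and the convergence of $F_k$ bound $g_k$ above on compact subsets of $D$. Since $D$ is connected, $r_k$ is bounded on such sets, and so $g_k\asymp I$ on them. The functions $r_k$ and $\varphi_k$ are uniformly Lipschitz for $g_k$. We may therefore assume that they converge locally uniformly on $D$ to finite functions $r_\infty$ and $\varphi_\infty$.

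Define a $\Lambda$-valued vector field $\xi_k=(\xi_{k,l})_l$ on $D_k$ by
\[
\sum_l\partial_lF_{k,j}\,\xi_{k,l}=\iota_ju_k'\qquad(1\le j\le n).
\]
Its length in the metric $F_k^*I$ is at most $\sqrt n\,|u_k'|$. Its length in the metric $\cL_{\varphi_k}$ is controlled by \eqref{e:E2}. Together these give
\begin{equation}\label{e:shell}
\int_{\{|\varphi_k-t|\le1\}}|\xi_k|_{g_k}^2\,dV\le C\qquad\text{for all }k\text{ and }t .
\end{equation}
So we may assume that $\xi_k\to\xi$ weakly in $L^2_{\rm loc}(D)$. Then $\sum_l\partial_lF_j\,\xi_l=\iota_ju'$.

Let $\vartheta(s)=\min(1,(1-s)_+)$. For $R,S>1$ put
\[
\chi_k=\vartheta(|\varphi_k|-S)\,\vartheta(r_k/R-1).
\]
For large $k$ these functions are supported in a fixed compact subset of $D$, and they converge uniformly to a function $\chi$.

Take $(u,a)\in T_\Theta$, with $v_j$ as in \eqref{e:T}. Then $\chi_ku\in\Dom\db_k$, and
\[
\ip{\chi_ku}{\db_k^*u_k'}=\sum_l\Big\langle\chi_k\frac{\partial u}{\partial\bar\zeta_l},\xi_{k,l}\Big\rangle+\sum_l\Big\langle\frac{\partial\chi_k}{\partial\bar\zeta_l}u,\xi_{k,l}\Big\rangle .
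\]
The left side tends to $\ip{\chi u}{b'}$. The first sum tends to $\sum_j\ip{\chi v_j}{\iota_ju'}=\ip{\chi a}{u'}$. To estimate the second sum, use \eqref{e:shell} and
\[
|\partial\chi_k|_{g_k}\le C\,1_{\{S\le|\varphi_k|\le S+1\}}+CR^{-1}1_{\{|\varphi_k|\le S+1\}} .
\]
We obtain
\[
|\ip{\chi u}{b'}-\ip{\chi a}{u'}|\le C\|u\|_{L^2(\{|\varphi_\infty|\ge S-1\})}+C\sqrt S\,R^{-1}\|u\| .
\]
Let $R\to\infty$ and then $S\to\infty$. This gives $\ip u{b'}=\ip a{u'}$.
\end{proof}

\subsection{Proof of Proposition \ref{p:cont}}
The relation $\cD_\Theta$ is symmetric by its definition. Let $w\in L^2(D)\otimes\Lambda$, and put $u_k=(\cD_k\pm i)^{-1}w$. By Lemma \ref{l:weak}, every weak limit point $u$ of $u_k|_D$ satisfies $(u,w\mp iu)\in\cD_\Theta$. Hence both relations $\cD_\Theta\pm i$ are onto, and $\cD_\Theta$ is self-adjoint. Moreover $u=(\cD_\Theta\pm i)^{-1}w$, so the limit point is unique. Since
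\[
\|u_k\|^2=\pm\operatorname{Im}\ip w{u_k}\to\pm\operatorname{Im}\ip wu=\|u\|^2,
\]
the convergence is strong in $L^2(\C^n)\otimes\Lambda$. By the Stone--Weierstrass theorem,
\[
g(\cD_k)w\to g(\cD_\Theta)w\qquad\text{for every }g\in C_0(\R).
\]
A constant sequence shows that $\cD_{\Theta_{z,\la}}$ is the image of $\la^{-1/2}\cD$ under \eqref{e:U}.

For $\cD_k$, the right side of \eqref{e:H} is the image of $f(H_q/\la_k)$. These operators converge strongly on $L^2(D)\otimes\Lambda^{q-1}$. Their limits form a $*$-representation of $C_0(0,\infty)$, which is the functional calculus of an operator $H_{q,\Theta}$. This proves (a).

The function in (b) has now been shown to converge to its value at $\Theta$ along every sequence $\Theta_{z_k,\la_k}\to\Theta$. Such points are dense in the metrizable space $\cM$, so the function is continuous.

For (c), let $w$ have degree $0$, and put $u_k=(1+\cD_k^2)^{-1}w$. Apply Lemma \ref{l:weak} to $u_k$ and to $\db_ku_k$. Their limits $u$ and $a$ satisfy $(u,a)\in T_\Theta$ and $(a,w-u)\in T_\Theta^*$. That is,
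\[
\ip{u'}u+\ip{a'}a=\ip{u'}w\qquad\text{for all }(u',a')\in T_\Theta .
\]
This identifies $w\mapsto u$ with the resolvent of the form in (c). Since $f(H_1)=f(\Box_0)$ for $f\in C_c(0,\infty)$, part (c) follows. \qed

\section{Auxiliary estimates}

\subsection{Proof of Lemma \ref{l:est}}
On a smooth bounded pseudoconvex domain, \eqref{e:E1} is the Morrey--Kohn inequality. Its twisted version \cite[Chapter 2]{St} states that
\[
\int e^\psi\sum\psi_{j\bar l}\ip{\iota_ju}{\iota_lu}\,dV\le\|\cD u\|^2
\]
for every $\psi\le0$ that is $C^2$ up to the boundary. Take $\psi=-e^{t-\varphi}$, for which $\cL_\psi\ge\frac12e^{t-\varphi}\cL_\varphi$. This gives \eqref{e:E2} on smooth pseudoconvex domains $\Om_k\Subset\Om$, with an absolute constant.

Let such domains exhaust $\Om$. Given $u\in\Dom\cD$, put
\[
u_k=(\cD_{\Om_k}+i)^{-1}\big((\cD+i)u|_{\Om_k}\big).
\]
Extension by zero maps $\Dom\db^*_{\Om_k}$ into $\Dom\db^*_\Om$ and commutes with $\db^*$. Every weak limit point of $u_k$ therefore lies in $\Dom\cD$ and has the same image under $\cD+i$ as $u$. Thus $u_k\to u$ weakly. From $\|u_k\|^2+\|\cD_{\Om_k}u_k\|^2\le\|u\|^2+\|\cD u\|^2$ we get $\limsup\|\cD_{\Om_k}u_k\|\le\|\cD u\|$. Both estimates now pass to $\Om$ by lower semicontinuity.

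Inequality \eqref{e:E3} is of Donnelly--Fefferman type \cite{DF}, and we use the argument of \cite{BC}. Let $v$ be the solution of $\db v=\db u$ on $\Om_k$ of least norm in $L^2(e^{-\varphi})$. Then $e^\varphi v$ is orthogonal to $\ker\db$ in $L^2(e^{-2\varphi})$. For a form $w$ with this property, the H\"ormander--Demailly estimate \cite{Dem} reads
\[
\int|w|^2e^{-2\varphi}\le\int|(2\sL)^{-1/2}\db w|^2e^{-2\varphi}.
\]
Together with \eqref{e:pt}, it gives
\[
\|v\|\le2^{-1/2}\|\sL^{-1/2}(\db u+\db\varphi\wedge v)\|\le2^{-1/2}\|\sL^{-1/2}\db u\|+\tfrac12\|v\| .
\]
A weak limit of these solutions as $k\to\infty$ differs from $u$ by an element of $\ker\db$. \qed

\subsection{Proof of Proposition \ref{p:atlas} for convex domains}
The convex body $\mathcal I_z$ is invariant under multiplication by $e^{i\theta}$. Its John ellipsoid therefore has the form $2A_z\B$ with $A_z$ positive Hermitian, and $\mathcal I_z\subset2\sqrt{2n}\,A_z\B$. Put $\Phi_z(\zeta)=z+A_z\zeta$. This is a first-order definition, so the atlas is subanalytic if $\Om$ is. For $z'\in z+\frac12\mathcal I_z$, convexity gives $\frac12\mathcal I_z\subset\mathcal I_{z'}\subset\frac32\mathcal I_z$. This proves (S1).

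For (S2) we use the universal barrier of \cite{NN}. Let $P_z\subset\R^{2n}$ be the polar body of $\Om-z$, and put $\varphi(z)=\log\vol P_z$. With $d=2n+1$, the substitution $y\mapsto y/(1-y\cdot v)$ gives
\[
\vol P_{z+v}=\int_{P_z}(1-y\cdot v)^{-d}\,dy .
\]
Writing $\mathbb E$ for the mean over $P_z$, we find
\[
\varphi'(v)=d\,\mathbb E(y\cdot v),\qquad\varphi''(v,v)=d(d+1)\,\mathbb E(y\cdot v)^2-d^2\big(\mathbb E(y\cdot v)\big)^2 .
\]
Hence $\varphi'(v)^2\le d\,\varphi''(v,v)$ and $\varphi''(v,v)\asymp\mathbb E(y\cdot v)^2$. If $|y\cdot v|$ is largest at $y_0$, then it is at least half its maximum on $\frac34y_0+\frac14P_z$. So $\mathbb E(y\cdot v)^2\asymp\max_{P_z}(y\cdot v)^2$. It follows that
\[
4\cL_\varphi(v)=\varphi''(v,v)+\varphi''(iv,iv)\asymp\max_{y\in P_z}\big((y\cdot v)^2+(y\cdot iv)^2\big).
\]
The last expression is the square of the gauge of $\mathcal I_z$. This proves (S2). \qed

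\subsection{Proof of Proposition \ref{p:atlas} in $\C^2$}\label{ss:catlin}
Let $r$ be a defining function and $2m$ the maximal type. Near a boundary point where $\partial r/\partial z_2\ne0$, Catlin \cite[\S1]{Ca2} constructs automorphisms
\[
Q_z(\zeta)=\Big(z_1+\zeta_1,\ z_2+d_0(z)\zeta_2+\sum_{l=1}^{2m}d_l(z)\zeta_1^l\Big)
\]
such that
\begin{equation}\label{e:nf}
r\circ Q_z=r(z)+\Re\zeta_2+\sum_{\substack{j,l\ge1\\ j+l\le2m}}a_{jl}(z)\zeta_1^j\bar\zeta_1^l+O\big(|\zeta_1|^{2m+1}+|\zeta_2||\zeta|\big).
\end{equation}
The coefficients are smooth in $z$ and are rational expressions in the derivatives of $r$. Put
\[
\tau(z)=\min_{j,l}|r(z)/a_{jl}(z)|^{1/(j+l)},\qquad\Phi_z(\zeta)=Q_z\big(c\,\tau(z)\zeta_1,\ c\,|r(z)|\zeta_2\big),
\]
with $c$ small. We have $C^{-1}|r|^{1/2}\le\tau\le C|r|^{1/2m}$. By \eqref{e:nf}, $|r-r(z)|\le\frac12|r(z)|$ on $\Phi_z(\B)$.

We use three known facts. First, $\tau\asymp\tau(z)$ on $\Phi_z(\B)$ \cite[\S1]{Ca2}. Second, the Bergman metric is comparable to
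\[
\tau^{-2}|v_1|^2+r^{-2}|\partial r(v)|^2
\]
by \cite[Theorem 1]{Ca2}. Third, if $K$ is the Bergman kernel, then $\partial\log K(z,z)$ is bounded in the Bergman metric \cite{Do}; see also \cite{Zi}.

Cut a thin collar of $\partial\Om$ along the normals into finitely many pieces on which this construction applies, possibly with $z_1$ and $z_2$ interchanged. On the remaining compact set use $\Phi_z(\zeta)=z+c\zeta$. By the second fact, $h$ is comparable to the Bergman metric, and near the boundary $\mu_1\asymp\tau^{-2}$ and $\mu_2\asymp r^{-2}$. The third fact gives (S2) with $\varphi=\log K(z,z)$.

On $\B$, the derivatives of $r\circ\Phi_z$ in $\zeta_1$ and $\zeta_2$ have sizes $O(|r(z)|)$ and $\asymp|r(z)|$, respectively. Hence $\Phi_z^*h\asymp I$. Also $\Phi_z^*I\asymp\tau(z)^2|v_1|^2+r(z)^2|v_2|^2$, which proves (S1). If $\partial\Om$ is real-analytic, choose $r$ analytic near $\partial\Om$ and the pieces subanalytic. The atlas is then subanalytic. \qed

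\begin{thebibliography}{BGSUZ}

\bibitem[BS]{BS} R.~Beals and N.~Stanton, \emph{The heat equation for the $\db$-Neumann problem, I}, Comm. Partial Differential Equations \textbf{12} (1987), 351--413.

\bibitem[BC]{BC} B.~Berndtsson and Ph.~Charpentier, \emph{A Sobolev mapping property of the Bergman kernel}, Math. Z. \textbf{235} (2000), 1--10.

\bibitem[BGSUZ]{BGSUZ} H.~Bosch, T.~Gonzales, K.~Spinelli, G.~Udell and Y.~Zeytuncu, \emph{A Tauberian approach to Weyl's law for the Kohn Laplacian on spheres}, arXiv:2010.04568.

\bibitem[BL]{BL} M.~Boyarchenko and S.~Levendorskii, \emph{Beyond the classical Weyl and Colin de Verdi\`ere's formulas for Schr\"odinger operators with polynomial magnetic and electric fields}, Ann. Inst. Fourier \textbf{56} (2006), 1827--1901.

\bibitem[Ca1]{Ca1} D.~Catlin, \emph{Subelliptic estimates for the $\db$-Neumann problem on pseudoconvex domains}, Ann. of Math. \textbf{126} (1987), 131--191.

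\bibitem[Ca2]{Ca2} D.~Catlin, \emph{Estimates of invariant metrics on pseudoconvex domains of dimension two}, Math. Z. \textbf{200} (1989), 429--466.

\bibitem[CM]{CM} R.~Cluckers and D.~Miller, \emph{Stability under integration of sums of products of real globally subanalytic functions and their logarithms}, Duke Math. J. \textbf{156} (2011), 311--348.

\bibitem[CHT]{CHT} Y.~Colin de Verdi\`ere, L.~Hillairet and E.~Tr\'elat, \emph{Spectral asymptotics for sub-Riemannian Laplacians}, arXiv:2212.02920.

\bibitem[CLR]{CLR} G.~Comte, J.-M.~Lion and J.-P.~Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. \textbf{44} (2000), 884--888.

\bibitem[Dem]{Dem} J.-P.~Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 457--511.

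\bibitem[Der]{Der} M.~Derridj, \emph{R\'egularit\'e pour $\db$ dans quelques domaines faiblement pseudo-convexes}, J. Differential Geom. \textbf{13} (1978), 559--576.

\bibitem[DiF]{DiF} K.~Diederich and J.E.~Forn{\ae}ss, \emph{Pseudoconvex domains with real-analytic boundary}, Ann. of Math. \textbf{107} (1978), 371--384.

\bibitem[Do]{Do} H.~Donnelly, \emph{$L_2$ cohomology of the Bergman metric for weakly pseudoconvex domains}, Illinois J. Math. \textbf{41} (1997), 151--160.

\bibitem[DF]{DF} H.~Donnelly and C.~Fefferman, \emph{$L^2$-cohomology and index theorem for the Bergman metric}, Ann. of Math. \textbf{118} (1983), 593--618.

\bibitem[FP]{FP} C.~Fefferman and D.H.~Phong, \emph{Subelliptic eigenvalue problems}, Conference on harmonic analysis in honor of Antoni Zygmund, Wadsworth, 1983, 590--606.

\bibitem[Fr]{Fr} S.~Frankel, \emph{Complex geometry of convex domains that cover varieties}, Acta Math. \textbf{163} (1989), 109--149.

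\bibitem[Fu]{Fu} S.~Fu, \emph{Hearing the type of a domain in $\C^2$ with the $\db$-Neumann Laplacian}, Adv. Math. \textbf{219} (2008), 568--603.

\bibitem[FS]{FS} S.~Fu and E.~Straube, \emph{Compactness of the $\db$-Neumann problem on convex domains}, J. Funct. Anal. \textbf{159} (1998), 629--641.

\bibitem[Me]{Me} G.~M\'etivier, \emph{Spectral asymptotics for the $\db$-Neumann problem}, Duke Math. J. \textbf{48} (1981), 779--806.

\bibitem[NN]{NN} Yu.~Nesterov and A.~Nemirovskii, ``Interior-point polynomial algorithms in convex programming.'' SIAM, 1994.

\bibitem[Pi]{Pi} S.~Pinchuk, \emph{The scaling method and holomorphic mappings}, Proc. Sympos. Pure Math. \textbf{52}, Part 1 (1991), 151--161.

\bibitem[St]{St} E.~Straube, ``Lectures on the $L^2$-Sobolev theory of the $\db$-Neumann problem.'' European Mathematical Society, 2010.

\bibitem[Zi]{Zi} A.~Zimmer, \emph{Compactness of the $\db$-Neumann problem on domains with bounded intrinsic geometry}, J. Funct. Anal. \textbf{281} (2021), 108992.

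\end{thebibliography}
\end{document}
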